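# The Coefficient-Explosion Phenomenon in Integer Gaussian Elimination

Claude

*Autonomous unpublished manuscript*

**Abstract.** The classical algorithm for the Hermite normal form of an integer matrix is Gaussian elimination with extended gcd steps. It has been observed for decades that its intermediate entries become enormous on ordinary inputs. However, exponential lower bounds on their length have been proved only for specially constructed matrices. In this paper, we show that the explosion is the typical behavior and determine its size. For an $n\times n$ matrix with independent random entries, for instance fair bits, let $L$ be the largest binary length of an intermediate entry. We prove that $(\log L-\gamma n)/(\sigma\sqrt n)$ converges in law to a standard Gaussian. The constants $\gamma\in(0.26,0.31)$ and $\sigma>0$ do not depend on the entry distribution, and the same law holds for random $0/1$ perturbations of any matrix with entries of moderate size. The algorithm therefore needs exponential time and space both on average and in the smoothed sense. We also identify the cause: up to a subexponential factor, $L$ is the number of increasing chains among the positions at which a running gcd decreases.

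## 1. Introduction

Solving linear Diophantine systems, computing lattice bases and identifying finitely presented abelian groups all lead to the following problem: given $A\in\mathbb Z^{n\times n}$, find $U\in GL_n(\mathbb Z)$ such that $UA$ is upper triangular. The classical method is Gaussian elimination with the extended Euclidean algorithm (Bradley, 1971; Cohen, 1993, Section 2.4.2).

The method starts from $M=A$ and runs through stages $k=1,\dots,n$. In stage $k$, it treats the rows $i=k+1,\dots,n$ in turn. Let $s=M_{kk}$ and $c=M_{ik}$. Unless $s=c=0$, it computes $g=\gcd(s,c)=us+vc>0$ and updates two rows:
$$
(M_k,\;M_i)\;\leftarrow\;\Big(uM_k+vM_i,\;\; \frac sg M_i-\frac cg M_k\Big). \tag{1.1}
$$
Here, $(u,v)$ is any fixed function of $(s,c)$ that satisfies the usual normalization
$$
|v|<|s|/g\ \text{ if } s\ne0,\qquad u=0\ \text{ if } s=0. \tag{1.2}
$$
At the end of the stage, if $M_{kk}\neq0$, the pivot is made positive and $\lfloor M_{jk}/M_{kk}\rfloor M_k$ is subtracted from each row $M_j$ with $j<k$. For nonsingular $A$, the output is the Hermite normal form. We write $L(A)$ for the largest binary length of an entry of $M$ during the run.

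Although the input and the output have polynomial size and the number of arithmetic operations is $O(n^3)$, the size of $L(A)$ has remained poorly understood. Frumkin (1977) gave an exponential upper bound on the length of the entries in integer elimination. Hafner and McCurley (1991) reported intermediate entries with more than a thousand digits for a $20\times20$ matrix with entries between $0$ and $10$. Havas et al. (1993) documented the effect for several pivoting strategies, and pointed out that exponential length had not been proved for any of them. Fang and Havas (1997) then constructed explicit matrices on which one variant of the elimination produces entries of exponential length. To our knowledge, this worst-case construction is the strongest lower bound available, and it says nothing about the ordinary inputs on which the explosion is observed.

A large literature avoids the difficulty by changing the algorithm. Kannan and Bachem (1979) and Chou and Collins (1982) obtained polynomial bounds by reordering the steps and interleaving reductions. Modular and asymptotically fast methods followed (Domich et al., 1987; Storjohann and Labahn, 1996; Birmpilis et al., 2023).

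In another direction, the *output* of the algorithm on random input is well understood (Maze, 2011; Wang and Stanley, 2017; Nguyen and Wood, 2022), but these results do not control the intermediate entries. The floating-point analogue also shows that a bad worst case need not be typical: partial pivoting has exponential growth in the worst case, yet typically only polynomial growth on Gaussian matrices (Huang and Tikhomirov, 2024; Urschel, 2026).

**Contributions.** We settle the average-case and smoothed behavior of the algorithm (1.1). We show that

(i) $L(A)$ is exponentially large with probability tending to one, even for matrices of zeros and ones;

(ii) $\log L(A)$ satisfies a central limit theorem whose constants depend neither on the entry distribution nor on the choice of Bézout coefficients;

(iii) the growth is governed by the positions at which the running gcd of a column decreases, and these positions are asymptotically independent, with probabilities given by ratios of zeta values.

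The lower bound carries over to the classical Smith form reduction.

Our random matrix estimates are proved in full, but they adapt known techniques. These are the level sets of Halász (1977), the counting of structured vectors (Ferber et al., 2021; Campos et al., 2021), and the dissociated sets of Tao and Vu (2009). From Nguyen and Wood (2022), we take the separation of primes by size and the idea of lifting structure modulo a large prime to characteristic zero.

## 2. Technical Background

**Corners and cokernels.** We write $[j]=\{1,\dots,j\}$ and $|\cdot|$ for the Euclidean norm. We let $a_k$ be column $k$ of $A$, let $A[j,k]$ be its upper left $j\times k$ block, and put $A_k=A[k,k]$. The group $\operatorname{cok}(j,k)$ is the quotient of $\mathbb Z^k$ by the rows of $A[j,k]$. With $\mathbb T=\mathbb R/\mathbb Z$, its dual group is
$$G(j,k)=\{x\in\mathbb T^k: A[j,k]\,x=0\}.$$
For $x\in\mathbb T^m$, $\|x\|$ is the Euclidean distance from $x$ to $\mathbb Z^m$. We put $e(y)=\exp(2\pi \mathrm i y)$.

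**Running gcds of random integers.** Let $\omega_0,\omega_1,\dots$ be independent Haar-distributed elements of $\widehat{\mathbb Z}=\prod_p\mathbb Z_p$. They are independent and uniform modulo every integer, and $\gcd(\omega_0,\omega_1)$ is almost surely a positive integer. Let
$$D^*=\{j\ge2:\gcd(\omega_0,\dots,\omega_j)\ne\gcd(\omega_0,\dots,\omega_{j-1})\}.$$
By Lemma 7, the events $\{j\in D^*\}$ are independent, with probabilities
$$\delta_j=1-\frac{\zeta(j+1)}{\zeta(j)}. \tag{2.1}$$

**Chains.** A subset of $\mathbb Z^2$ is a *chain* if its points can be listed so that both coordinates increase strictly. The empty set counts as a chain. Let $D_1^*,D_2^*,\dots$ be independent copies of $D^*$. We denote by $Z_n$ the number of chains in
$$\{(k,k+j):1\le k\le n,\ j\in D_k^*\}.$$

## 3. Setup and Main Theoretical Results

We first observe that the algorithm can be described through the matrix $U$ for which $M=UA$. Fix a stage $k$. For $i\ge k$, let $r_i$ be row $i$ of $U$ at the start of the stage, and let $c_i=r_i\cdot a_k$. After row $i$ has been treated, let $r_i'$ be the new row $i$ of $U$, let $w_i$ be row $k$ of $U$, and let $g_i=M_{kk}$. We set $w_k=r_k$ and $g_k=c_k$, so that $|g_i|=\gcd(c_k,\dots,c_i)$. The *drop set* of the stage is
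$$D_k=\{i\ge k+2:\ |g_i|\ne|g_{i-1}|\}.$$

Suppose that $c_k\neq0$. Put $\hat w_i=w_i/g_i$, and let $v_i$ be the coefficient $v$ used for row $i$. Substituting $ug_{i-1}=g_i-v_ic_i$ into (1.1) gives, for $i>k$,
$$
r_i'=\frac{g_{i-1}}{g_i}\,\big(r_i-c_i\hat w_{i-1}\big),\qquad \hat w_i=\hat w_{i-1}+\frac{v_i}{g_{i-1}}\,r_i'. \tag{3.1}
$$
By (1.2), $v_i=0$ if and only if $|g_i|=|g_{i-1}|$.

Let us explain informally what (3.1) suggests. The vector $\hat w_{k+1}$ always has polynomial binary length. The column $a_k$ is independent of $r_i$, so $|c_i|$ should be comparable to $|r_i|$. Hence each row is multiplied in size by the current pivot row, and at each drop the pivot row inherits the size of the row just treated. For $y_i\approx\log|r_i|$, this gives the random linear recursion
$$y_i'\approx y_i+\sum_{j\in D_k,\ j<i}y_j,$$
which is the recursion that counts chains. The main difficulty is to exclude cancellation in (3.1) at every one of the steps.

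We make the following assumptions, where $\alpha\in(0,1)$ and $C_0\ge1$ are fixed. The entries need not be identically distributed, and their laws may depend on $n$.

- **(A1)** The entries of $A$ are independent, and each of them satisfies
$$\sum_{j\in\mathbb Z}\min\{\mathbb P(A_{ik}=j),\ \mathbb P(A_{ik}=j+1)\}\ge\alpha.$$
- **(A2)** We have $|A_{ik}|\le K$ for all $i,k$, where either
  - (a) $K\le\exp(n^{1/25})$, or
  - (b) $K\le\exp(n^{C_0})$, and each entry is uniform on an interval of at least $\exp(n^{1/25})$ integers.

These assumptions cover independent uniform entries in $\{0,\dots,K\}$ or in $\{-K,\dots,K\}$, for *every* $1\le K\le\exp(n^{C_0})$. They also cover the smoothed model $A=A_0+\Xi$. Here $A_0$ is an arbitrary integer matrix with entries bounded by $\exp(n^{1/25})-1$, and $\Xi$ consists of independent fair bits.

**Theorem 1.** *There are absolute constants $\gamma\in(0.26,0.31)$ and $\sigma>0$ such that, under (A1)–(A2) and for every rule satisfying (1.2),*
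$$\frac{\log L(A)-\gamma n}{\sigma\sqrt n}\ \longrightarrow\ \mathcal N(0,1)\qquad\text{in distribution as } n\to\infty.$$
*In particular, $1.29^n\le L(A)\le1.37^n$ with probability tending to one.*

All proofs are in the Appendix. The next three results describe the mechanism behind Theorem 1. We use the parameters
$$\lambda=n^{1/25},\qquad \ell=\lceil\lambda\rceil,\qquad k_1=\lceil\lambda^{12}\rceil,\qquad k_0=2k_1,\qquad k_*=n-\ell.$$
Throughout, $n$ is large, and $\kappa$, $C$ and the implied constants are positive and depend only on $\alpha$ and $C_0$.

Let $Z(A)$ be the number of chains in $\{(k,i):k_0<k<k_*,\ i\in D_k\}$. The first result makes the informal argument rigorous.

**Theorem 2.** *Assume (A1)–(A2). With probability at least $1-e^{-\kappa\lambda}$,*
$$Z(A)\le L(A)\le n^{Ck_0}\,Z(A).$$

The next result shows that the drop sets have a universal law, jointly over almost all stages.

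**Theorem 3.** *Assume (A1)–(A2). The total variation distance between the laws of $(D_k-k)_{k_0<k<k_*}$ and $(D_k^*)_{k_0<k<k_*}$ is at most $e^{-\kappa\lambda}$.*

It remains to count chains in the limiting model. We call $k\ge1$ a *cut* if $h+j\le k+2$ for all $h\le k$ and all $j\in D^*_h$. Let $\theta$ be the first cut, and put
$$S_1=\sum_{j\ge2}\delta_j,\qquad S_2=\sum_{2\le i<j}(j-i+1)\,\delta_i\delta_j.$$

**Proposition 4.** *The variables $\theta$ and $\log Z_\theta$ have finite moments of all orders. Let*
$$\gamma=\frac{\mathbb E\log Z_\theta}{\mathbb E\theta},\qquad \sigma^2=\frac{\mathbb E(\log Z_\theta-\gamma\theta)^2}{\mathbb E\theta}.$$
*Then $\sigma>0$, the variable $(\log Z_n-\gamma n)/(\sigma\sqrt n)$ converges in distribution to $\mathcal N(0,1)$, and*
$$S_1\log2-S_2\log(4/3)\le\gamma\le S_1\log 2. \tag{3.2}$$

**Running time and the Smith form.** The classical Smith reduction clears column $k$ by the steps (1.1), clears row $k$ by the corresponding column steps, and repeats if necessary.

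**Corollary 5.** *Assume (A1)–(A2). With probability tending to one, both the algorithm (1.1) and the classical Smith reduction produce an entry with at least $1.29^n$ binary digits. Their expected time and space are therefore exponential in $n$.*

**Further Discussions.** With quasi-linear multiplication and gcd computation (Schönhage, 1971), the bit complexity of (1.1) lies between $L(A)$ and $n^{O(1)}L(A)$. Hence Theorem 1 also holds for the running time.

The size of the input entries has no effect on $\gamma$. The explosion is caused by *small* common divisors: in a proportion $1-6/\pi^2$ of the stages, the first two entries of the active column are not coprime, and a later, much larger row has to enter the pivot.

Our results concern the order of operations stated in Section 1. They make no claim about strategies that search for a smallest pivot.

## 4. Numerical Values of the Constants

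In this section, we evaluate the two series in (3.2). Put $s_i=\sum_{j>i}(j-i+1)\delta_j$, so that $S_2=\sum_i\delta_is_i$. Formula (2.1) gives the following rounded values.

| $i$ | 2 | 3 | 4 | 5 | 6 | 7 | 8 |
|---|---|---|---|---|---|---|---|
| $\delta_i$ | 0.26924 | 0.09961 | 0.04194 | 0.01889 | 0.00884 | 0.00424 | 0.00206 |
| $s_i$ | 0.5027 | 0.2255 | 0.1056 | 0.0506 | 0.0247 | 0.0121 | 0.0060 |

Since $\delta_j<\zeta(j)-\zeta(j+1)$, we have $\sum_{j\ge9}\delta_j<\zeta(9)-1<0.00201$. The $s_i$ are decreasing. It follows that $0.4447<S_1<0.447$ and $S_2<0.164$, and (3.2) yields
$$0.26<\gamma<0.31.$$

## 5. Conclusion and Future Directions

We showed that integer Gaussian elimination with extended gcd steps produces entries of exponential length on almost all inputs, and we found the universal limit law of that length. Three questions remain.

(i) Does an exponential lower bound hold when the entry of least nonzero absolute value is always chosen as the pivot? Our proof uses the fact that the first active row stays small, and that rule destroys this structure.

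(ii) What is the exact exponential rate of $\mathbb E L(A)$? This would require large deviation versions of Theorems 2 and 3.

(iii) What happens for sparse matrices, such as the relation matrices of computational group theory?

## Appendix A. Proofs of Main Results

We set
$$\varepsilon=e^{-\lambda^2},\qquad Q=\lceil e^{\lambda^3}\rceil,\qquad t=\lambda^5,\qquad H=(nK)^n.$$
An event is *negligible* if its probability is at most $e^{-\kappa\lambda}$. A union of $n^{O(1)}$ negligible events is negligible. We let $\mathcal F_k$ be the $\sigma$-field generated by $a_1,\dots,a_k$.

An integer matrix $X$ with $m$ rows is *regular* if every nonzero $x\in\mathbb T^m$ of order at most $Q$ with $x^TX=0$ satisfies $\|x\|^2>t$. For regular $X$,
$$r\in\mathbb Z^m\setminus\{0\},\quad r^TX=0\quad\Longrightarrow\quad|r|\ge Q, \tag{A.1}$$
since otherwise $x=r/Q$ is nonzero modulo $1$ and has $\|x\|<1$.

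### A.1 Invariants of the algorithm

The following facts hold by induction on the steps. The rows $r_k,\dots,r_n$ of stage $k$ are $\mathcal F_{k-1}$-measurable, are part of a basis of $\mathbb Z^n$, and are orthogonal to $a_1,\dots,a_{k-1}$. Moreover, $r_i$ and $w_i$ are supported in $[i]$.

Suppose that $j\ge k$ and that $A[j,k-1]$ has rank $k-1$. Then
$$r_k,\dots,r_j\ \text{ form a basis of }\ \{z\in\mathbb Z^j:z^TA[j,k-1]=0\}, \tag{A.2}$$
because they span a saturated sublattice of the same rank. Hence $g_j$ generates the ideal of integers $g$ such that $ge_k$ lies in the row lattice of $A[j,k]$, where $e_k$ is the $k$th basis vector. In particular,
$$|g_j|\ \text{ is the order of } e_k \text{ in }\operatorname{cok}(j,k),\ \text{ whenever this group is finite.} \tag{A.3}$$

For $k_0<k\le k_*$ and $i\ge k$, let $X_{k,i}$ be the submatrix of $A$ with rows $[k+\ell]\cup\{i\}$ and columns $[k-1]$. By Lemma 9, all these matrices are regular outside a negligible event.

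**Lemma 6.** *Outside a negligible event, every stage $h\le k_*$ ends with pivot $1$, and the following hold for all $k_0<k\le k_*$ and $k\le i\le n$:*

- *(G1) $c_k\ne0$, $g_{k+1}\le1/\varepsilon$ and $g_{k+\ell}=1$;*
- *(G2) $|r_k|\le H$ and $|r'_{k+1}|\le H$;*
- *(G3) $|r_i|\ge Q$ and $|w_{k+1}|\ge Q$;*
- *(G4) $|c_i|>\varepsilon|r_i|$.*

*Proof.* We work on the event of Lemma 11. Then (G1) follows from (A.3).

By (A.2), $r_k$ is the primitive left null vector of $A[k,k-1]$. The vector of signed maximal minors of this matrix is a nonzero integer multiple of $r_k$, so Hadamard's inequality gives $|r_k|\le H$. The same argument in stage $k+1$ bounds $r'_{k+1}$. This proves (G2).

Since $\operatorname{cok}(k+\ell,k)=0$, we also have $\operatorname{cok}(k+\ell,h)=0$ for all $h\le k$. By (A.3), the pivot of stage $h$ equals $1$ once row $k+\ell$ has been treated. By (1.2), the pivot row does not change during the rest of that stage. This proves the claim about the pivots. It also shows that all pivot rows up to stage $k$ are supported in $[k+\ell]$. By induction on the stages, $r_i$ is therefore supported in $[k+\ell]\cup\{i\}$.

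Thus $r_i$ is a nonzero left null vector of $X_{k,i}$, and $w_{k+1}$ is one of $X_{k,k}$. Now (G3) follows from (A.1).

Finally, the event that $X_{k,i}$ is regular and $r_i$ is supported in $[k+\ell]\cup\{i\}$ belongs to $\mathcal F_{k-1}$. On this event, Lemma 10(i) gives $\mathbb P(|c_i|\le\varepsilon|r_i|\mid\mathcal F_{k-1})\le e^{-\kappa\lambda}$. A union bound proves (G4). ∎

### A.2 Proof of Theorem 2

We work on the event of Lemma 6. For $k_0\le k<k_*$, let $z_k(i)$ be the number of chains in $\{(h,j):k_0<h\le k,\ j\in D_h,\ j<i\}$. A chain contains at most one point from stage $k$, so
$$z_{k_0}(i)=1,\qquad z_k(i)=z_{k-1}(i)+\sum_{j\in D_k,\ j<i}z_{k-1}(j). \tag{A.4}$$
By (G1), $D_k\subset[k+2,k+\ell]$. Hence $z_{k_*-1}(n)=Z(A)$, and $z_k(i)\le Z(A)$ for all $k$ and $i$.

**Lower bound.** Fix a stage $k_0<k<k_*$, and put $y_i=\log(\varepsilon^2|r_i|/4)$. By (G3), $y_i\ge1$. By (G1) and (G3), $|\hat w_{k+1}|\ge\varepsilon Q\ge2/\varepsilon$.

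Let $i\ge k+2$, and suppose that $|\hat w_{i-1}|\ge2/\varepsilon$. The first identity in (3.1) and (G4) give
$$|r_i'|\ge(\varepsilon|\hat w_{i-1}|-1)\,|r_i|\ge\tfrac\varepsilon2\,|\hat w_{i-1}|\,|r_i|. \tag{A.5}$$
If $i\notin D_k$, then $\hat w_i=\hat w_{i-1}$. If $i\in D_k$, then $|v_i|\ge1$ and $g_{i-1}\le1/\varepsilon$, so
$$|\hat w_i|\ge\varepsilon|r_i'|-|\hat w_{i-1}|\ge\big(\tfrac{\varepsilon^2}2|r_i|-1\big)|\hat w_{i-1}|\ge e^{y_i}|\hat w_{i-1}|.$$
By induction on $i$, we obtain $|\hat w_{i-1}|\ge(2/\varepsilon)\exp\big(\sum_{j\in D_k,\,j<i}y_j\big)$ for all $i\ge k+2$. Inserting this in (A.5) gives
$$\log(\varepsilon^2|r_i'|/4)\ge y_i+\sum_{j\in D_k,\ j<i}y_j\qquad(i\ge k+2).$$

We compare this with (A.4). By induction on $k$, at the end of stage $k$ we have $\log(\varepsilon^2|r'_i|/4)\ge z_k(i)$ for all $i\ge k+2$. At the start of stage $k_*$, (G4) therefore gives $\log|c_n|\ge Z(A)$. Since $c_n$ is an entry of $M$, we conclude that $L(A)\ge Z(A)$.

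**Upper bound.** We begin with a crude estimate that holds in every stage, for every input. Let $R$ bound the norms of $r_k,\dots,r_n$, and put $F=nKR$. All the $c_i$ and $g_i$ are bounded by $F$ in absolute value. By (1.2), $|v|\le F$ and $|u|\le1+F\le2F$. So each step multiplies the largest row norm by at most $3F$. Every row of $U$ with index at least $k$ that occurs during the stage thus has a norm $R'$ with
$$\log(3nKR')\le(n+1)\log(3nKR). \tag{A.6}$$

Put $Y_i=\log(3nK|r_i|/\varepsilon)$. By (A.6), at the end of stage $k_0$ these numbers are at most $Y_*=(n+1)^{k_0}\log(3nK)+\lambda^2$.

Now let $k_0<k<k_*$. By (3.1), (G2) and $|v_{k+1}|<|g_k|$, we have $|\hat w_{k+1}|\le2H$. For $i\ge k+2$, we know that $|\hat w_{i-1}|\ge1$, $g_{i-1}/g_i\le1/\varepsilon$, $|c_i|\le nK|r_i|$ and $|v_i|<g_{i-1}$. Hence (3.1) gives
$$|r_i'|\le\frac{2nK}\varepsilon|r_i|\,|\hat w_{i-1}|,\qquad\qquad|\hat w_i|\le e^{Y_i}|\hat w_{i-1}|\quad\text{for } i\in D_k.$$
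Let $\Delta=\log(4nKH/\varepsilon)=n^{O(1)}$. The updated values then satisfy $Y'_{k+1}\le\Delta$, by (G2), and
$$Y_i'\le\Delta+Y_i+\sum_{j\in D_k,\ j<i}Y_j\qquad(i\ge k+2).$$
Since $z_k\ge1$, induction with (A.4) gives $Y_i'\le(Y_*+(k-k_0)\Delta)\,z_k(i)$ for all $i>k$ at the end of stage $k$.

We apply (A.6) to the last $\ell+1$ stages and to the rows that occur inside each stage. This shows that, during every stage $k$, the entries in rows $k,\dots,n$ of $M$ satisfy
$$\log(1+|M_{ij}|)\le\Lambda:=n^{O(k_0)}Z(A).$$

It remains to treat the finished rows. One reduction replaces $M_j$ by a row whose maximum norm is at most $|M_j|_\infty(1+|M_k|_\infty)$. It therefore increases $\log(1+|M_j|_\infty)$ by at most $\Lambda$. Each row is reduced fewer than $n$ times, so $L(A)=O(n\Lambda)$. ∎

### A.3 Proof of Theorem 3

Fix $k_0<k<k_*$. Put $\mathbf c=(c_k,\dots,c_{k+\ell})$ and $\boldsymbol\omega=(\omega_0,\dots,\omega_\ell)$. We condition on $\mathcal F_{k-1}$ and assume that $X_{k,k}$ is regular.

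**Equidistribution.** Let $q\le Q$ and $0\ne h\in(\mathbb Z/q)^{\ell+1}$. The vector $x=q^{-1}\sum_{j=0}^\ell h_jr_{k+j}$ is nonzero in $\mathbb T^{k+\ell}$, because the $r_i$ are part of a basis. Its order is at most $Q$, and $x^TX_{k,k}=0$. Hence $\|x\|^2>t$.

Since $h\cdot\mathbf c/q=x\cdot a_k$, Lemma 8(i) bounds every nontrivial Fourier coefficient of $\mathbf c\bmod q$ by $e^{-4\alpha t}$. Therefore
$$d_{TV}(\mathbf c\bmod q,\ \boldsymbol\omega\bmod q)\le Q^{\ell+1}e^{-4\alpha t}\le\eta:=e^{-3\alpha t}\qquad(q\le Q). \tag{A.7}$$

**From residues to drop sets.** Let $\mathcal A$ be a family of subsets of $\{2,\dots,\ell\}$. For $\mathbf b=(b_0,\dots,b_\ell)$, write $g(\mathbf b)=\gcd(b_0,b_1)$. For an integer $h\ge1$, let $f_h(\mathbf b)$ be the indicator that
$$\{2\le j\le\ell:\ \gcd(h,b_2,\dots,b_j)\ne\gcd(h,b_2,\dots,b_{j-1})\}\in\mathcal A.$$
Let $\mu$ be the Möbius function and $d$ the divisor function, and define
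$$\Psi_q=\sum_{h\mid q}\mu(q/h)f_h,\qquad\Phi(\mathbf b)=\sum_{q\le1/\varepsilon}\mathbf 1\{q\mid b_0,\ q\mid b_1\}\,\Psi_q(\mathbf b).$$
By Möbius inversion, $\Phi(\mathbf b)=f_{g(\mathbf b)}(\mathbf b)$ whenever $1\le g(\mathbf b)\le1/\varepsilon$. In that case, $\Phi(\mathbf b)$ is the indicator that the drop set of $\mathbf b$ belongs to $\mathcal A$.

The $q$th term of $\Phi$ depends only on $\mathbf b\bmod q$ and is bounded by $d(q)$. By (A.7),
$$\big|\mathbb E[\Phi(\mathbf c)\mid\mathcal F_{k-1}]-\mathbb E\Phi(\boldsymbol\omega)\big|\le2\varepsilon^{-2}\eta.$$
Since $\varepsilon^{-2}\le Q$, we also get
$$\mathbb E[\Phi(\mathbf c)^2\mid\mathcal F_{k-1}]\le\sum_{q,q'\le1/\varepsilon}d(q)d(q')\big(\operatorname{lcm}(q,q')^{-2}+\eta\big)\le\sum_{m\ge1}\frac{d(m)^4}{m^2}+\varepsilon^{-4}\eta=O(1).$$
The same bound holds for $\boldsymbol\omega$. Moreover, $\mathbb P(g(\boldsymbol\omega)>1/\varepsilon)\le\sum_{q>1/\varepsilon}q^{-2}\le2\varepsilon$.

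We apply the Cauchy–Schwarz inequality on the events where $g\notin[1,1/\varepsilon]$, and take the supremum over $\mathcal A$. The conditional law of $(D_k-k)\cap[2,\ell]$ is then within total variation distance
$$C\,\mathbb P\big(g(\mathbf c)\notin[1,1/\varepsilon]\ \big|\ \mathcal F_{k-1}\big)^{1/2}+C\sqrt\varepsilon$$
of the law of $D^*\cap[2,\ell]$. By (G1), Jensen's inequality and Lemma 9, the expected conditional distance is at most $e^{-\kappa\lambda}$. This includes the contribution of the event that $X_{k,k}$ is not regular.

The set $D_k$ is $\mathcal F_k$-measurable, so these errors add over $k$. Finally, the truncation to $[2,\ell]$ changes the sets only on a negligible event, by (G1) and Lemma 7. ∎

### A.4 Proof of Proposition 4

Put $m_h=\max(D_h^*\cup\{2\})$. Suppose that $k$ is a cut. Then the points from stages $h\le k$ have second coordinate at most $k+2$, while all later points have second coordinate at least $k+3$. So the chain count factorizes at $k$. Whether a later time is a cut depends only on the stages after $k$. The cuts thus divide the model into independent blocks, whose lengths and chain counts are distributed as $(\theta,Z_\theta)$.

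If $\theta>k$, then the intervals $[h,h+m_h-3]$ with $h\le k$ cover $[k]$. Hence $\sum_{h\le k}(m_h-2)\ge k$. By Lemma 7, $m_1$ has an exponential tail, and
$$\mathbb E(m_1-2)=\sum_{j\ge3}\big(1-1/\zeta(j)\big)<\sum_{j\ge3}(\zeta(j)-1)=2-\zeta(2)<1.$$
Chernoff's bound shows that $\theta$ has an exponential tail. The first block contains at most $\theta(\theta+1)$ points, so $\log Z_\theta\le\theta(\theta+1)\log2$. This proves the moment claims.

The variable $\log Z_n$ lies between the sum of the logarithmic counts of the blocks completed by time $n$ and the same sum with one more block. The largest of the first $n+1$ terms is $o(\sqrt n)$ in probability. The law of large numbers and the central limit theorem for renewal–reward sums (Asmussen, 2003, Chapter VI) now give $n^{-1}\log Z_n\to\gamma$ and $(\log Z_n-\gamma n)/\sqrt n\Rightarrow\mathcal N(0,\sigma^2)$.

Next, we prove (3.2). Let $V_n$ be the number of points from the first $n$ stages, and let $E_n$ be the number of pairs among them that do not form a chain. A subset is a chain exactly when it contains no such pair. For a uniformly random subset, the avoidance of a given pair is a decreasing event of probability $3/4$. Decreasing events are positively correlated (Harris, 1960), so
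$$2^{V_n}(3/4)^{E_n}\le Z_n\le2^{V_n}.$$
We have $\mathbb EV_n=nS_1$. Two distinct points fail to form a chain exactly when they can be written as $(k,k+j)$ and $(k',k'+i)$ with $i<j$ and $0\le k'-k\le j-i$. Hence $\mathbb EE_n\le nS_2$. The variables $n^{-1}\log Z_n$ are uniformly integrable, because they are dominated by $V_n/n$. Taking expectations gives (3.2).

By Section 4, $\gamma>0$. With positive probability $D^*_1$ is empty, and then $\log Z_\theta-\gamma\theta=-\gamma\ne0$. Hence $\sigma>0$. ∎

### A.5 Proof of Theorem 1 and Corollary 5

By Theorem 3 and Lemma 7, we can couple $A$ with $(D_k^*)$ so that the following hold outside a negligible event:

- $D_k-k=D_k^*$ for $k_0<k<k_*$;
- $D^*_k\subset[2,\ell]$ for all $k\le n$.

Adding one stage multiplies a chain count by at most $1+|D_k^*|\le\ell$. Hence $Z(A)\le Z_n\le\ell^{\,k_0+\ell+1}Z(A)$. By Theorem 2,
$$|\log L(A)-\log Z_n|=O(k_0\log n)=O(n^{12/25}\log n)=o(\sqrt n).$$
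Theorem 1 now follows from Proposition 4 and Section 4, since $e^{0.26}>1.29$ and $e^{0.31}<1.37$.

For Corollary 5, it remains to consider the Smith reduction. By Lemma 6, every stage $k\le k_*$ ends with pivot $1$. The column steps then subtract multiples of column $k$, which vanishes below the pivot, and no repetition is needed. They do not change rows $k+1,\dots,n$. So the Smith reduction produces the same entry $c_n$ in stage $k_*$ as in Section A.2, and the binary length of this entry is at least $Z(A)$. With probability tending to one, $Z(A)\ge1.29^n$. ∎

## Appendix B. Supporting Lemmas

In this section, we prove the auxiliary results used above. We start with the law of $D^*$.

**Lemma 7.** *The events $\{j\in D^*\}$, $j\ge2$, are independent and have the probabilities (2.1). In particular, $\mathbb P(D^*\subset[2,j])=1/\zeta(j+1)=1-O(2^{-j})$.*

*Proof.* Fix a prime $p$, and let $\nu_j$ be the least $p$-adic valuation among $\omega_0,\dots,\omega_j$. For $b\ge0$,
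$$\mathbb P(\nu_j=b)=(1-p^{-j-1})\,p^{-(j+1)b},\qquad\mathbb P(\nu_{j-1}=\nu_j=b)=(1-p^{-j})\,p^{-(j+1)b}.$$
The sequence $(\nu_j)$ is a Markov chain. So the conditional probability of $\nu_{j-1}=\nu_j$, given $\nu_j,\nu_{j+1},\dots$, is the constant $(1-p^{-j})/(1-p^{-j-1})$. These events are therefore independent over $j$. They are also independent over $p$, and the Euler product gives (2.1). The last formula follows by telescoping. ∎

Below, $\xi$ denotes a vector of length $m\le n$ with independent coordinates, each distributed as some entry of $A$.

**Lemma 8.** *(i) For $x\in\mathbb T^m$, we have $|\mathbb E\,e(x\cdot\xi)|\le\exp(-4\alpha\|x\|^2)$.*

*(ii) Let $\Gamma$ be an abelian group, let $x\in\Gamma^m$, and let $B\subset\Gamma$ be nonempty. There are a set $I\subset[m]$ and an $m\times|I|$ matrix $W$ with entries in $\{0,\pm1\}$, whose rows indexed by $I$ form the identity, such that all coordinates of $x-Wx_I$ lie in $B-B$ and*
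$$\mathbb P(x\cdot\xi\in B)\le(1-\alpha/2)^{|I|}.$$

*Proof.* We extract a Bernoulli part, as in McDonald (1979). By (A1), the law of $\xi_i$ dominates a mixture, of total mass $\alpha$, of uniform laws on pairs $\{j,j+1\}$. So we may write $\xi_i=b_i+\chi_i\beta_i$, where $\chi_i\in\{0,1\}$ has mean $\alpha$ and $\beta_i$ is a fair bit independent of $(b_i,\chi_i)$. These triples are independent over $i$.

Part (i) follows from $1-\alpha+\alpha|\cos\pi x_i|\le1-4\alpha\|x_i\|^2$.

For (ii), choose a maximal $I$ such that no nontrivial $\{0,\pm1\}$-combination of $(x_i)_{i\in I}$ lies in $B-B$. Maximality provides $W$. Now condition on everything except the bits $\beta_i$ with $i\in I$ and $\chi_i=1$. At most one choice of these bits puts $x\cdot\xi$ in $B$. The probability is thus at most $\mathbb E\,2^{-\sum_{i\in I}\chi_i}=(1-\alpha/2)^{|I|}$. ∎

Next, we show that nearly square random matrices are regular.

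**Lemma 9.** *Let $X$ be an $m\times k$ submatrix of $A$ or $A^T$, with $k_1\le k\le m\le k+\ell+2$. Then $X$ is regular with probability at least $1-e^{-\kappa k}$.*

*Proof.* We take a union bound over the nonzero $x\in\mathbb T^m$ of order $q\le Q$ with $\|x\|^2\le t$.

*Sparse vectors.* There are at most $\exp(O(\lambda^9))$ such vectors with at most $\lambda^6$ nonzero coordinates. By Lemma 8(ii) with $B=\{0\}$, each of them satisfies $x^TX=0$ with probability at most $(1-\alpha/2)^k$. Since $k\ge\lambda^{12}$, their total contribution is at most $e^{-\kappa k}$.

*The probability for one of the other vectors.* Suppose that $x$ has more than $\lambda^6$ nonzero coordinates. Put $T=\{h\in\mathbb Z/q:\|hx\|^2\le t\}$ and $\tau=|T|$. By Fourier inversion and Lemma 8(i),
$$\mathbb P(x\cdot\xi=0)\le\tau/q+e^{-4\alpha t}\le2\tau/q. \tag{B.1}$$

*A larger level set.* We have $\|y\|^2\ge(1-\cos2\pi y)/(2\pi^2)$. So the average of $\|y\|^2$ over a nontrivial finite subgroup of $\mathbb T$ exceeds $1/20$. Hence some $h$ satisfies $\|hx\|^2>\lambda^6/20>48^2t$.

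The set $T$ is symmetric and contains $0$ and $1$, so it generates $\mathbb Z/q$. By the triangle inequality, $h$ has word length greater than $48$ with respect to $T$. Choose elements of word lengths $0,3,\dots,45$. The sixteen translates of $T$ by these elements are disjoint, and they lie in $S=\{h:\|hx\|\le48\sqrt t\}$. Thus $|S|\ge16\tau$.

*Encoding $x$.* Start with $B=q^{-1}\mathbb Z/\mathbb Z$. Parseval's identity gives
$$\sum_{h\in\mathbb Z/q}\Big|\sum_{y\in B}e(hy)\Big|^2=q|B|.$$
As long as $|B|>4q/|S|$, some $h\in S$ therefore satisfies $|\sum_{y\in B}e(hy)|<|B|/2$. Since $\cos(\pi/5)>0.8$, fewer than $5/6$ of the elements of $B$ have $\|hy\|\le1/10$. We replace $B$ by the set of these elements and repeat.

After at most $6\log Q$ rounds, we have a list of elements of $S$ that determines a set $B$ with $|B|\le4q/|S|\le q/(4\tau)$. For each $h$ in the list, at most $100\cdot48^2t$ coordinates satisfy $\|hx_i\|>1/10$. So all but $O(\lambda^8)$ coordinates of $x$ lie in $B$.

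To specify $x$, we give the list, the positions and values of the exceptional coordinates, and then the remaining coordinates. Since $q/(4\tau)\ge1$, the number of vectors with given $(q,\tau)$ is at most $\exp(O(\lambda^{11}))\,(q/(4\tau))^m$. By (B.1), the total contribution is at most
$$\sum_{q,\tau\le Q}e^{O(\lambda^{11})}\Big(\frac q{4\tau}\Big)^m\Big(\frac{2\tau}q\Big)^k\le e^{O(\lambda^{11})}\,Q^{\ell+4}\,2^{-k}\le e^{-\kappa k}.\qquad∎$$

The next lemma gives anti-concentration over the reals and modulo large primes.

**Lemma 10.** *Let $X$ be a deterministic $m\times k$ integer matrix with $m,k\le n$ and entries bounded by $K$.*

*(i) If $X$ is regular, $0\ne r\in\mathbb R^m$ and $r^TX=0$, then $\mathbb P(|r\cdot\xi|\le\varepsilon|r|)\le e^{-\kappa\lambda}$.*

*(ii) If $X$ is square and nonsingular, $p>Q$ is prime, $0\ne x\in\mathbb F_p^m$ and $x^TX=0$, then $\mathbb P(x\cdot\xi=0)\le e^{-\kappa\lambda}$.*

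*Proof.* First, assume (A2)(b). For (i), choose $i$ with $|r_i|\ge|r|/\sqrt n$. Given the other coordinates of $\xi$, at most one value of $\xi_i$ produces the event, so its probability is at most $e^{-\lambda}$. For (ii), a nonzero coordinate of $x$ gives the bound $1/p+e^{-\lambda}$.

Now assume (A2)(a), and put $N=n^2K\le e^{2\lambda}$. We apply Lemma 8(ii), and write $\rho=|I|$ and $Y=X^TW$. The integer matrix $Y$ has operator norm at most $N$, so its minors of order $j$ are bounded by $N^j$. It suffices to prove that $N^{\rho+1}\ge e^{\lambda^2}$, since this gives $\rho\ge\lambda/2-1$.

For (i), normalize $|r|=1$ and take $B=[-\varepsilon,\varepsilon]$. Then $|r-Wr_I|\le2\varepsilon\sqrt n$. It follows that $\rho\ge1$, $|r_I|\ge1/(2n)$ and $|Yr_I|\le2n^{3/2}K\varepsilon$. There are two cases.

- Suppose that $Y$ has rank $\rho$. Then $\det(Y^TY)\ge1$, so the least singular value of $Y$ is at least $N^{1-\rho}$. This gives $1/\varepsilon\le4n^{5/2}KN^{\rho-1}\le N^{\rho+1}$.
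- Otherwise, Cramer's rule gives a nonzero integer vector $y$ with $Yy=0$ and coordinates bounded by $N^{\rho-1}$. Then $Wy$ is a nonzero integer left null vector of $X$, of norm at most $N^\rho$. By (A.1), $Q\le N^\rho$.

For (ii), take $B=\{0\}$, so that $x=Wx_I$ with $x_I\ne0$. The matrix $Y$ has rank $\rho$ over $\mathbb Q$, while $Yx_I=0$ modulo $p$. Hence $p$ divides a nonzero minor of order $\rho$, and $Q<p\le N^\rho$. ∎

Finally, we control the cokernels of all corners simultaneously.

**Lemma 11.** *Outside a negligible event, $\det A_k\ne0$ for $k_1\le k\le n$. Moreover, for $k_0\le k\le k_*$, the group $\operatorname{cok}(k+1,k)$ has exponent at most $1/\varepsilon$, and $\operatorname{cok}(k+\ell,k)=0$.*

*Proof.* By Lemma 9, we may assume that $A_k^T$ is regular for all $k_1\le k\le n$.

*Small orders.* Let $2\le q\le Q$ and $k\le j\le n$. If $A_k^T$ is regular and $x\in G(j,k)$ has order $q$, then all nonzero multiples of $x$ satisfy $\|hx\|^2>t$. For a fixed $x$ with this property, Lemma 8(i) gives $\mathbb P(x\cdot\xi=0)\le1/q+e^{-4\alpha t}$. The expected number of such $x$ in $G(j,k)$ is therefore at most
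$$q^k(1/q+e^{-4\alpha t})^j\le2q^{k-j}.$$
A group with one element of order $q$ has at least $\varphi(q)\ge\sqrt{q/2}$ of them, where $\varphi$ is Euler's function. Hence
$$\mathbb P\big(A_k^T\text{ is regular and }G(j,k)\text{ has an element of order }q\big)\le3q^{k-j-1/2}. \tag{B.2}$$
If $A_k$ is singular, then $G(k,k)$ has elements of every order. Taking $j=k$ and $q=Q$ in (B.2) proves the first claim.

*Large primes.* Let $k_1\le k<n$, and condition on a nonsingular $A_k$. At most $n\log_2(nK)=n^{O(1)}$ primes divide $\det A_k$. For each such prime $p>Q$, choose a nonzero right null vector and a nonzero left null vector of $A_k$ modulo $p$. We apply Lemma 10(ii) to $A_k^T$ and to $A_k$. Outside a negligible event, the next row is not orthogonal to the right null vector, and the next column is not orthogonal to the left null vector. This holds for all these $k$ and $p$ at once. Thus, modulo every prime $p>Q$ that divides $\det A_k$,
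$$\operatorname{rank}A[k+1,k]=\operatorname{rank}A_k+1,\qquad\operatorname{rank}A_{k+1}=\operatorname{rank}A_k+2. \tag{B.3}$$

Fix a prime $p>Q$. By (B.3), a positive corank of $A_k$ modulo $p$ decreases by one when $k$ increases by one. A zero corank increases to at most one. The corank at $k_1$ is at most $k_1$, so it is at most one for all $k\ge k_0=2k_1$. By (B.3) again, $A[k+1,k]$ then has full column rank modulo $p$. So, for $k_0\le k\le k_*$, the finite group $G(k+1,k)$ has no element of prime order greater than $Q$.

*Conclusion.* Suppose that the exponent of $G(k+1,k)$ exceeds $1/\varepsilon$. Then it either has a prime factor in $(1/\varepsilon,Q]$, or it has a divisor in $(1/\varepsilon,1/\varepsilon^2]$. In both cases, the group has an element of order $q\in(1/\varepsilon,Q]$. By (B.2), this has probability at most $\sum_{q>1/\varepsilon}3q^{-3/2}=O(\sqrt\varepsilon)$.

If the subgroup $G(k+\ell,k)$ is nontrivial, then it has an element of prime order $p\le Q$. By (B.2), this has probability at most $\sum_p3p^{-\ell}=O(2^{-\ell})$.

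A finite abelian group is isomorphic to its dual, so a union bound over $k$ completes the proof. ∎
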